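\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}

\title{Non-genericity of radial focusing for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a radially symmetric porous medium flow, a hole in the support closes like the self-similar solution of Aronson and Graveleau. Experiments and numerical computations have long indicated that this behaviour is exceptional without symmetry. We prove that it is, for every exponent $m>1$ and in every dimension $d\ge2$. When gas is injected into an empty container with generic boundary data, the flow has no singularity modelled on an Aronson--Graveleau solution, or on a cylinder over one. More precisely, the data which produce a $k$-dimensional radial focusing have codimension at least $(k-1)(k+2)/2$. The proof compares the number of slowly decaying solutions of the linearized equation with the number of space-time translations. It needs no regularity of the free boundary.
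\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and physical motivations}
The porous medium equation
\begin{equation}\label{eq:PME}
u_t=\Delta u^m,\qquad m>1,
\end{equation}
governs the density $u\ge0$ of a gas in a porous material and, for $m=4$, the height of a viscous gravity current. The support of a solution expands with finite speed, and its holes are filled in finite time. The closing of a hole is called \emph{focusing}. It is the basic mechanism by which the flow loses regularity.

In 1993 Aronson and Graveleau \cite{AG93} constructed, in each dimension at least two, a one-parameter family of radial self-similar solutions whose hole is a ball of radius proportional to $(-t)^\alpha$, with $1/2<\alpha<1$. The speed of the interface thus blows up as the hole closes. Angenent and Aronson \cite{AA95} then proved that these solutions describe the focusing of radially symmetric flows.

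Do they also describe typical flows? Laboratory experiments \cite{Diez}, numerical simulations \cite{BAA} and formal asymptotics \cite{AABL} indicate that they do not: a slightly oval hole becomes more and more elongated as it closes. One therefore expects radial focusing to be non-generic; see the survey \cite{Aro16}. To our knowledge, this has not been proved for any value of $m$ or in any dimension.

\subsection{Main results}
Fix $m>1$, $T>0$ and a bounded smooth domain $\Omega\subset\R^d$, $d\ge2$. We consider the filling of an empty container:
\begin{equation}\label{eq:BVP}
u_t=\Delta u^m\ \text{ in }\Omega\times(0,T],\qquad u(\cdot,0)=0,\qquad u^m=g\ \text{ on }\partial\Omega\times(0,T].
\end{equation}
The datum $g$ belongs to the set $\cG$ of continuous functions on $\partial\Omega\times[0,T]$ that are smooth and positive for $t>0$. We give $\cG$ the uniform distance.

For $2\le k\le d$, a \emph{$k$-profile} is a solution $u_*$ on $\R^d\times(-\infty,0]$ which, in suitable orthonormal coordinates $x=(x',y)\in\R^k\times\R^{d-k}$, is an Aronson--Graveleau solution in $x'$ and is independent of $y$. It satisfies $u_*(\rho x,\rho^{1/\alpha}t)=\rho^bu_*(x,t)$, where
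\[
\alpha=\alpha(m,k)\in(1/2,1),\qquad b=\frac{2-1/\alpha}{m-1}>0 .
\]
Its hole is the set $\{\sigma<0\}$, where $\sigma(x,t)=|x'|-\xi_0(-t)^\alpha$ and $\xi_0>0$ is the parameter of the family.

\begin{definition}\label{def:focus}
A point $(x_0,t_0)\in\Omega\times(0,T)$ is a point of \textbf{$k$-dimensional radial focusing} of $u$ if there is a $k$-profile $u_*$ such that the rescalings
\[
u_\rho(x,t)=\rho^{-b}u(x_0+\rho x,t_0+\rho^{1/\alpha}t)
\]
converge to $u_*$ locally uniformly on $\R^d\times(-\infty,0]$ as $\rho\to0$, and vanish on any given compact subset of $\{\sigma<0\}$ when $\rho$ is small.
\end{definition}

We say that a set $\cZ\subset\cG$ has \emph{codimension at least $c$} if there is a finite-dimensional space $F\subset C^\infty(\partial\Omega\times[0,T])$ such that, for every $g\in\cG$, the slice $\cZ\cap(g+F)$ is a Lipschitz image of a subset of $\R^{\dim F-c}$.

\begin{theorem}\label{thm:main}
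Let $m>1$ and $2\le k\le d$. The set of $g\in\cG$ for which the solution of \eqref{eq:BVP} has a point of $k$-dimensional radial focusing is contained in a countable union of closed subsets of $\cG$, each of codimension at least $(k-1)(k+2)/2$.
\end{theorem}

The number $(k-1)(k+2)/2$ is the dimension of the space of shapes of ellipsoids in $\R^k$. It is at least two, so we obtain the following.

\begin{corollary}\label{cor:generic}
The positive data $g\in C^\infty(\partial\Omega\times[0,T])$ for which the solution of \eqref{eq:BVP} has a point of radial focusing, of any dimension, form a set which is meagre in the $C^\infty$ topology and shy in the sense of \cite{HSY}. In particular, an arbitrarily small smooth perturbation of the data removes all such points at once.
\end{corollary}

\begin{remark}
Exceptional data exist. For instance, take for $\Omega$ the hole of an Aronson--Graveleau solution $u_*$ at some time, regard that time as the initial one, and let $g$ be the trace of $u_*^m$, continued smoothly past the focusing time.
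\end{remark}

\begin{remark}
Our notion of genericity refers to boundary data; we make no claim about generic initial data for the Cauchy problem. Nor do we identify the generic focusing behaviour, which is expected to be the elongated one described in \cite{AABL}. The non-radial self-similar solutions of \cite{AA01} are not considered here.
\end{remark}

\subsection{Previous work}
For the general theory of \eqref{eq:PME} we refer to V\'azquez \cite{Vaz}. The stability of the planar Aronson--Graveleau solutions was studied numerically by Betel\'u, Aronson and Angenent \cite{BAA}, who found perturbations of wave number two to be unstable. Angenent and Aronson \cite{AA01} analysed the linearized operator rigorously, and showed that non-radial self-similar solutions bifurcate from the radial ones as $m$ varies. Thus the existence of an unstable elliptical mode is not a discovery of this paper. We include a short proof, valid for all $m$ and $k$, because we need the mode in a specific function space. Our contribution is the passage from the linear picture to a statement about all solutions of the nonlinear problem.

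The general scheme comes from the theory of minimal submanifolds, where it goes back to White \cite{Whi}. For submanifolds with isolated singularities it was developed by Li and Wang \cite{LW} and by Carlotto, Li and Wang \cite{CLW}. From these two papers we use the following technique: cover the singular objects by countably many classes whose members stay close to one model at all small scales, parametrize finite-dimensional slices of each class by Lipschitz maps, and count slow modes against translations. We also use a three-scale inequality of the kind introduced by Simon \cite{Sim}, and the duality between Runge approximation and unique continuation \cite{Lax}.

\subsection{Approach}
The main difficulty is that the linearized equation degenerates on the free boundary. This set moves with the data, and away from the focusing point we know nothing about its regularity. We avoid the problem by working with the potential $U=\int_0^tu^m\,ds$, in the spirit of the Baiocchi--Duvaut transformation. It solves $U_t=(\Delta U)^m$. The difference of two potentials obeys a maximum principle, and $u^m$ is a barrier which vanishes exactly where the equation degenerates. All our estimates can then be made in the uniform norm.

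Near a point of radial focusing, $U$ vanishes to order $\theta=b+2$. We call a homogeneous solution of the linearized equation \emph{slow} if its degree is less than $\theta$. If two solutions both focus radially and we align their focusing points, their difference can have almost no slow component. There are at least $d+1+(k-1)(k+2)/2$ slow modes, whereas the alignment uses only $d+1$ parameters. We show that the remaining modes can be excited from $\partial\Omega$, and the theorem follows.

\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up the potentials and the linearized problem. In Section \ref{sec:spectral} we count the slow modes and state the constraint on differences of focusing solutions. Section \ref{sec:control} is about boundary control, and Section \ref{sec:proof} contains the proofs of the main results. The construction of the elliptical mode and the three-cylinder inequality are given in Appendices \ref{app:ODE} and \ref{app:three}.

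\section{Notation, setup and preliminary results}\label{sec:prelim}

We write $Q_\rho=B_\rho\times(-\rho^{1/\alpha},0]$ and $\theta=b+2$. A function $Z$ is \emph{homogeneous of degree $\lambda$} if $Z(\rho x,\rho^{1/\alpha}t)=\rho^\lambda Z(x,t)$ for all $\rho>0$.

\subsection{Solutions and their potentials}
We use the following standard facts \cite{DiB,Vaz}. For $g\in\cG$, problem \eqref{eq:BVP} has a unique bounded weak solution $u\ge0$. It is continuous away from $\partial\Omega\times\{0\}$, and smooth where it is positive, up to the lateral boundary. If $u(x,t)>0$, then $u(x,s)>0$ for all $s>t$. If $g_j\to g$ in $\cG$, then $u_j\to u$ locally uniformly on $\overline\Omega\times(0,T]$.

The \emph{potential} of $u$ is $U(x,t)=\int_0^tu^m(x,s)\,ds$. Integrating the equation in time gives
\begin{equation}\label{eq:potential}
\Delta U=u,\qquad U_t=u^m,\qquad \{U>0\}=\{u>0\}.
\end{equation}
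In particular $U$ is $C^1$ in the interior, and there it depends continuously on $g$ in $C^1_{\rm loc}$. Since $\theta-1/\alpha=mb$, the relations \eqref{eq:potential} are preserved by the rescaling
\[
U_{z,\rho}(x,t)=\rho^{-\theta}U(x_0+\rho x,t_0+\rho^{1/\alpha}t),\qquad z=(x_0,t_0).
\]
The difference $W=U-\tilde U$ of two potentials satisfies
\begin{equation}\label{eq:diff}
W_t=a\,\Delta W,\qquad a=m\int_0^1\big(su+(1-s)\tilde u\big)^{m-1}ds .
\end{equation}
By convexity of $u\mapsto u^m$, it also satisfies
\begin{equation}\label{eq:sub}
W_t\le mu^{m-1}\Delta W,\qquad\text{and}\qquad W\le0\ \text{ on }\{u=0\}.
\end{equation}

\begin{lemma}[Maximum principle]\label{lem:MP}
Let $O$ be a bounded, relatively open subset of $\R^d\times(-\infty,t_1]$. Let $W\in C(\overline O)$, and suppose that $W_t$ and the distributional Laplacian $\Delta W$ are continuous in $O$. If $W_t\le a\Delta W$ in $O$ for some function $a\ge0$, then $W$ attains its maximum on $\overline O\setminus O$.
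\end{lemma}

\begin{proof}
Let $\delta>0$. At a maximum point of $W-\delta t$ in $O$ we would have $W_t\ge\delta$, hence $\Delta W>0$. Then $W(\cdot,t)$ would be strictly subharmonic near a local maximum, which is impossible. Now let $\delta\to0$.
\end{proof}

\subsection{The Aronson--Graveleau solutions}
We recall the result of \cite{AG93}. For $m>1$ and $k\ge2$ there is $\alpha\in(1/2,1)$ such that, for each $\xi_0>0$, equation \eqref{eq:PME} has a continuous weak solution
\[
u_*(x,t)=(-t)^{\alpha b}\,\Phi(\xi),\qquad \xi=|x'|(-t)^{-\alpha},
\]
with the following properties. The function $\Phi$ vanishes on $[0,\xi_0]$, and is smooth and positive on $(\xi_0,\infty)$. Moreover, with $A=m\Phi^{m-1}$ and for some $c>0$,
\begin{equation}\label{eq:AG}
A(\xi)\sim(m-1)\alpha\xi_0\,(\xi-\xi_0)\quad(\xi\downarrow\xi_0),\qquad\qquad \Phi(\xi)\sim c\,\xi^b\quad(\xi\to\infty).
\end{equation}
The first relation is Darcy's law at the interface. The second says that $u_*$ extends continuously to $t=0$, with $u_*(x,0)=c|x'|^b$. Thus $\{u_*>0\}=\{\sigma>0\}$ in $\R^d\times(-\infty,0]$.

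On $(\xi_0,\infty)$ we have
\[
-\alpha b\Phi+\alpha\xi\Phi'=(\Phi^m)''+\tfrac{k-1}{\xi}(\Phi^m)' .
\]
So every critical point of $\Phi$ there is a strict local maximum. Since $\Phi\to\infty$, there are none, and $\Phi'>0$.

The potential $U_*=\int_{-\infty}^tu_*^m\,ds$ satisfies \eqref{eq:potential}. It is radial in $x'$, so for $i\le k$
\begin{equation}\label{eq:Gamma}
\partial_iU_*=x_i\,(-t)^{\alpha b}\,\Gamma(\xi),\qquad \Gamma(\xi)=\xi^{-k}\int_0^\xi\Phi(s)s^{k-1}ds .
\end{equation}
We have $\xi\Gamma'=\Phi-k\Gamma$, and integrating the equation for $\Phi$ gives $(\Phi^m)'=\alpha\xi(\Phi-(b+k)\Gamma)$. Hence $\Gamma'$ and $(\Phi^m)'$ are bounded near $\xi_0$.

\begin{definition}
A rescaled potential $U$, with $u=\Delta U$, is \textbf{$\eps$-close} to $u_*$ if it is defined on $Q_2$ and
\[
|u-u_*|+|U-U_*|\le\eps\ \text{ on }Q_2,\qquad U=0\ \text{ on }Q_2\cap\{\sigma\le-\eps\}.
\]
\end{definition}

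If $z$ is a point of radial focusing with profile $u_*$, then $U_{z,\rho}\to U_*$ in $C^1_{\rm loc}(\R^d\times(-\infty,0])$. Indeed, any ball lies in the hole of $u_*$ at some time $t_1$, so on that ball $U_{z,\rho}=\int_{t_1}^tu_\rho^m\,ds$ for small $\rho$. The gradients converge by elliptic estimates. In particular, for each $\eps>0$, $U_{z,\rho}$ is $\eps$-close to $u_*$ for all small $\rho$.

\subsection{The linearized boundary value problem}
Fix $g\in\cG$ and $T'\in(0,T)$. Put
\[
L=\partial_t-mu^{m-1}\Delta,\qquad D=\{u>0\}\subset\overline\Omega\times(0,T'] .
\]
Note that $L(u^m)=0$ in $D$. Let $\mathcal H$ be the space of smooth functions on $\partial\Omega\times[0,T]$ which vanish near $t=0$.

\begin{lemma}\label{lem:linear}
Let $H\in\mathcal H$, and let $f$ be smooth with compact support in $D$. There is a unique $W=W^{H,f}\in C(\overline\Omega\times[0,T'])$ which solves $LW=f$ in $D$, equals $H$ on the lateral boundary, and vanishes outside $D$ and near $t=0$.
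\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:MP}. For existence, choose $t_1>0$ such that $H$ and $f$ vanish for $t\le 2t_1$. The time slices of $D$ increase with $t$. Hence $D\cap\{t>t_1\}$ can be exhausted by finite unions of cylinders $\Omega_i\times(s_i,s_{i+1}]$ on whose closures $u>0$, where the $\Omega_i$ are increasing smooth open sets containing a fixed collar of $\partial\Omega$.

On each such union we solve the uniformly parabolic equation $LW=f$, one cylinder after the other. We take the datum $H$ on $\partial\Omega$, and zero on the rest of the parabolic boundary. Since $L((1+t)u^m)=u^m$, these solutions satisfy $|W|\le M(1+t)u^m$ with $M$ independent of the union. A subsequence converges to the required function.
\end{proof}

\begin{lemma}\label{lem:derivative}
Let $F\subset\mathcal H$ be finite-dimensional. Suppose that $g_j,\tilde g_j\to g$ in $\cG$, that $\tilde g_j-g_j\in F$, and that $(\tilde g_j-g_j)/c_j\to h$ for some positive numbers $c_j\to0$. Put $H=\int_0^th\,ds$. Then $(\tilde U_j-U_j)/c_j\to W^{H,0}$ locally uniformly in $\Omega\times(0,T']$.
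\end{lemma}

\begin{proof}
Let $W_j=(\tilde U_j-U_j)/c_j$. All elements of $F$ vanish up to some time $t_1>0$, and so does $W_j$. For $t\ge t_1$ the data $g_j$ are bounded below by a positive constant. Therefore $\tilde U_j(\cdot,t)\le U_j(\cdot,t+Cc_j)$ on $\partial\Omega$ for $t\le T'$, with $C$ independent of $j$. By \eqref{eq:diff} and Lemma \ref{lem:MP}, the same inequality holds in $\Omega$. It also holds with the two potentials exchanged. Since $\partial_tU_j=u_j^m$, we obtain
\[
|W_j|\le Cu^m+o(1)\qquad\text{uniformly on }\overline\Omega\times(0,T'].
\]

On compact subsets of $D$, equation \eqref{eq:diff} for $W_j$ is uniformly parabolic. Its coefficient converges to $mu^{m-1}$ uniformly, and smoothly in the interior. By interior estimates and the usual barriers at $\partial\Omega$, every subsequence of $(W_j)$ has a uniformly convergent subsequence. The limit has the properties that characterize $W^{H,0}$.
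\end{proof}

\section{A spectral perspective on focusing}\label{sec:spectral}

Fix a $k$-profile $u_*$, and let $L_*=\partial_t-mu_*^{m-1}\Delta$. Let $\cX$ be the Banach space of bounded continuous functions on $Q_1$ which vanish on $\{\sigma\le0\}$ and solve $L_*W=0$ on $\{\sigma>0\}$. Its norm is $\|W\|=\sup_{Q_1}|W|$.

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
Suppose $|W_j|\le1$ on $Q_1$, and either
\begin{enumerate}
\item[(i)] $W_j\in\cX$ for all $j$, or
\item[(ii)] $W_j=(U_j-\tilde U_j)/c_j$, where $c_j>0$, the potentials $U_j,\tilde U_j$ are $\eps_j$-close to $u_*$, and $\eps_j\to0$.
\end{enumerate}
Then a subsequence converges to some $W\in\cX$, uniformly on $Q_\rho$ for every $\rho<1$.
\end{lemma}

\begin{proof}
In case (i) put $\eps_j=0$ and $u_j=u_*$. In both cases $\partial_tW_j=a_j\Delta W_j$, where $a_j\to mu_*^{m-1}$ uniformly on $Q_1$ and smoothly on compact subsets of $Q_1\cap\{\sigma>0\}$. So a subsequence converges smoothly on these subsets. Also $W_j=0$ on $\{\sigma\le-\eps_j\}$. It remains to prove the following: for each $(x_0,t_0)\in Q_1\cap\{\sigma=0\}$ and each $\delta>0$, we have $|W_j|\le3\delta$ on a fixed neighbourhood of $(x_0,t_0)$ for all large $j$.

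\smallskip\noindent\emph{Case 1: $t_0<0$.} Then $x_0'\ne0$ and $\sigma_t(x_0,t_0)>0$, while $u_*(x_0,t_0)=0$. Hence there are $\eta,c>0$ such that, for large $j$, $\sigma_t-a_j\Delta\sigma\ge c$ on the space-time ball $N\Subset Q_1$ of radius $\eta$ about $(x_0,t_0)$. For $M$ large and independent of $j$, the function
\[
\varphi=M(\sigma+\eps_j)+\eta^{-2}\big(|x-x_0|^2+(t-t_0)^2\big)
\]
satisfies $\varphi_t\ge a_j\Delta\varphi$ in $N\cap\{\sigma>-\eps_j\}$. It dominates $|W_j|$ on the boundary of this set, and therefore inside. This proves the assertion.

\smallskip\noindent\emph{Case 2: $t_0=0$.} Choose $\eta$ with $B_\eta(x_0)\Subset B_1$, and $K\ge1$ with $2dm\,u_j^{m-1}\le K$ on $Q_1$ for all $j$. We may assume $\delta<1$. Put $t_1=-\delta\eta^2/K$. By Case 1 there is $s>0$ such that, for large $j$, $W_j(\cdot,t_1)\le\delta$ on $\overline B_\eta(x_0)\cap\{\sigma\le s\}$. On the rest of this ball, $u_j(\cdot,t_1)$ is bounded below by a positive constant. So, for $M$ large and independent of $j$, the function
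\[
\varphi=Mu_j^m+\delta+\eta^{-2}\big(|x-x_0|^2+K(t-t_1)\big)
\]
dominates $W_j$ on the parabolic boundary of $B_\eta(x_0)\times(t_1,0]$. It satisfies $\varphi_t\ge mu_j^{m-1}\Delta\varphi$ where $u_j>0$. By \eqref{eq:sub} and Lemma \ref{lem:MP}, $W_j\le\varphi$ in the whole cylinder. Since $u_*(x_0,0)=0$, we get $W_j\le3\delta$ near $(x_0,0)$ for large $j$. The lower bound follows by applying the same argument to $-W_j$.
\end{proof}

\subsection{Counting slow modes}
Differentiating \eqref{eq:potential} shows that $u_*^m$ and $\partial_iU_*$, $i\le k$, belong to $\cX$. Their degrees are $\theta-1/\alpha$ and $\theta-1$. Since $u_*$ does not depend on $y$, the functions $y_ju_*^m$ also belong to $\cX$. Their degree is $\theta+1-1/\alpha$, which is less than $\theta$ because $\alpha<1$. The next statement, proved in Appendix \ref{app:ODE}, provides the modes that elongate the hole.

\begin{proposition}\label{prop:mode}
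There are $\kappa\in(0,b]$ and a positive function $h$ on $[\xi_0,\infty)$, Lipschitz near $\xi_0$, such that for every harmonic quadratic form $P$ on $\R^k$ the function
\[
Z_P=P(x')\,(-t)^{\alpha(b-\kappa)}\,\Gamma(\xi)h(\xi),
\]
extended by zero to the hole, is continuous up to $t=0$ and solves $L_*Z_P=0$ on $\{\sigma>0\}$. It is homogeneous of degree $\theta-\kappa$.
\end{proposition}

Define the subspaces
\[
E_0=\operatorname{span}\{u_*^m,\partial_1U_*,\dots,\partial_kU_*\},\qquad E_1=\operatorname{span}\{y_ju_*^m,\ Z_P\},\qquad E=E_0\oplus E_1
\]
of $\cX$. The listed types of modes have different angular dependence in $x'$ or different dependence on $y$. So the sum is direct, and
\begin{equation}\label{eq:dim}
\dim E_1=(d-k)+\tfrac12(k-1)(k+2).
\end{equation}

By Lemma \ref{lem:compact}, the dilation operator $(\mathsf TW)(x,t)=W(x/2,2^{-1/\alpha}t)$ is compact on $\cX$. Fix $\lambda<\theta$, larger than the degrees of all the modes above, such that no eigenvalue of $\mathsf T$ has modulus $2^{-\lambda}$. Put $\mathsf S=2^\lambda\mathsf T$. The Riesz decomposition gives an invariant splitting $\cX=\cX_+\oplus\cX_-$, with a bounded projection $\Pi$ onto $\cX_+$. The powers of $\mathsf S|_{\cX_-}$ and of $(\mathsf S|_{\cX_+})^{-1}$ tend to zero in norm.

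By the choice of $\lambda$ we have $E\subset\cX_+$. For $Z\in E$ and $W\in\cX_-$ it follows that $\Pi\mathsf T(Z-W)=\mathsf TZ$. Since $\mathsf T$ is invertible on $E$, there is $c_0\in(0,1]$ such that
\begin{equation}\label{eq:transverse}
\sup_{Q_{1/2}}|Z-W|\ge c_0\|Z\|\qquad\text{for all }Z\in E,\ W\in\cX_- .
\end{equation}

\subsection{Differences of focusing solutions}
The following statement is proved in Appendix \ref{app:three}.

\begin{proposition}\label{prop:cone}
For every $\eta>0$ there is $\eps>0$ with the following property. Let $U,\tilde U$ be rescaled potentials such that $U_{0,\rho}$ and $\tilde U_{0,\rho}$ are $\eps$-close to $u_*$ for all $\rho\in(0,1]$. Then there is $W\in\cX_-$ with
\[
\sup_{Q_{1/2}}|U-\tilde U-W|\le\eta\,\sup_{Q_1}|U-\tilde U| .
\]
\end{proposition}

We denote by $\eps(u_*)$ the value of $\eps$ that corresponds to $\eta=c_0/4$.

\section{Boundary control of the slow modes}\label{sec:control}

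In this section $g\in\cG$, and $z=(x_0,t_0)$ is a point of radial focusing of $u$ with profile $u_*$. We fix $T'\in(t_0,T)$. For a function $W$ on $\Omega\times[0,T']$ we define $W_{z,\rho}$ by the same formula as $U_{z,\rho}$.

\begin{proposition}\label{prop:runge}
Let $Z\in E_1$ and $\eta>0$. For every sufficiently small $\rho$ there is $H\in\mathcal H$ such that
\[
\sup_{Q_1}\big|(W^{H,0})_{z,\rho}-Z\big|\le\eta .
\]
\end{proposition}

\begin{proof}
We work in the rescaled variables and only for $t\le0$. The symbols $\Omega$, $D$, $L$ and $W^{H,f}$ now refer to the rescaled solution $u_\rho$, and we write $U_\rho=U_{z,\rho}$. We regard $Z$ as a function on $\R^d\times(-\infty,0]$.

\smallskip\noindent\emph{Step 1: producing $Z$ with an interior source.}
Let $\chi=\chi_1(x')\chi_2(y)\chi_3(t)$ be a product of smooth, compactly supported cutoff functions, with $\chi=1$ near $\overline{Q_1}$. Choose $t_1<-1$ such that $\chi=0$ for $t\le t_1+1$. On $\{\sigma>0\}$ put
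\[
f_0=L_*(\chi Z)=Z\,L_*\chi-2mu_*^{m-1}\nabla\chi\cdot\nabla Z .
\]
The function $\nabla_yZ$ is locally bounded. The function $\nabla_{x'}Z$ is locally bounded away from $\{x'=0\}$, and $\nabla\chi_1=0$ near $x'=0$. Hence $f_0$, extended by zero to $\{\sigma\le0\}$, is continuous. It has compact support and vanishes near $\overline{Q_1}$. We can therefore choose a smooth function $f$, with compact support in $\{\sigma>0,\ t_1<t<0\}\setminus\overline{Q_1}$, such that
\[
\int_{t_1}^0\sup_x|f-f_0|\,dt\le\eta/3 .
\]

For small $\rho$, the solution $u_\rho$ is bounded below on the support of $f$, so $W_\rho=W^{0,f}$ is defined. It vanishes for $t\le t_1$. For $t\ge t_1$, Lemma \ref{lem:MP} gives
\[
|W_\rho|\le M(t-t_1)\min\{1,u_\rho^m\},
\]
with $M$ independent of $\rho$. Together with interior estimates, this shows that any sequence $\rho\to0$ has a subsequence along which $W_\rho$ converges locally uniformly. The limit $W$ is bounded, vanishes on $\{\sigma\le0\}$ and for $t\le t_1$, and solves $L_*W=f$ on $\{\sigma>0\}$.

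We have $u_*^{m-1}\le C(1+|x|^2)$ for $t_1\le t\le0$. So, for $K$ large and any $\delta>0$, Lemma \ref{lem:MP} gives
\[
|W-\chi Z|\le\int_{t_1}^t\sup_x|f-f_0|\,ds+\delta e^{Kt}(1+|x|^2).
\]
Letting $\delta\to0$, we find $|W-Z|\le\eta/3$ on $Q_1$. Consequently $|W_\rho-Z|\le2\eta/3$ on $Q_1$ for all small $\rho$.

\smallskip\noindent\emph{Step 2: the source is connected to the boundary.}
We claim that, for small $\rho$, each point of $\operatorname{supp}f$ can be joined to $\partial\Omega$ by a path in $D\setminus\overline{Q_1}$ on which $t$ is constant.

Choose $R$ larger than the values of $|x'|$ on $\operatorname{supp}f$, and such that $U_*>1+\sup_{Q_1}U_*$ when $|x'|=R$ and $t_1\le t\le0$. From the given point, move radially outwards in $x'$ until $|x'|=R$. These segments fill a compact subset of $\{\sigma>0\}\setminus\overline{Q_1}$. So for small $\rho$ they lie in $D$, and $U_\rho>\sup_{Q_1}U_\rho$ at their endpoints.

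The function $U_\rho(\cdot,t)$ is subharmonic. Hence every component of $\{U_\rho(\cdot,t)>\sup_{Q_1}U_\rho\}\subset\overline\Omega$ meets $\partial\Omega$. Such a component avoids $\overline{Q_1}$, and lies in $D$ by \eqref{eq:potential}. This proves the claim.

\smallskip\noindent\emph{Step 3: replacing the source by boundary data.}
Fix $\rho$ as in Steps 1 and 2. It suffices to show that $W^{0,f}$ lies in the closure of $\{W^{H,0}:H\in\mathcal H\}$ in $C(\overline{Q_1})$. Let $\nu$ be a finite signed measure on $\overline{Q_1}$ which annihilates every $W^{H,0}$. By the Hahn--Banach theorem, we need only prove that $\int W^{0,f}d\nu=0$.

Let $\tilde D$ be the open set obtained from $D\cap\{t<0\}$ by attaching an exterior collar along the lateral boundary. Extend the coefficient of $L$ to a smooth positive function on $\tilde D$. Define a distribution $\phi$ on $\tilde D$ by
\[
\langle\phi,\psi\rangle=\int W^{0,\psi|_D}\,d\nu,\qquad\psi\in C_c^\infty(\tilde D).
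\]
It has order zero by Lemma \ref{lem:MP}, and it vanishes in the exterior collar.

Let $\psi\in C_c^\infty(\tilde D\setminus\overline{Q_1})$, and let $H$ be its trace on the lateral boundary. By uniqueness, $W^{0,L\psi}=\psi-W^{H,0}$. Therefore $\langle\phi,L\psi\rangle=0$. This means that $\phi$ solves the adjoint equation
\[
\phi_t+\Delta(mu_\rho^{m-1}\phi)=0\qquad\text{in }\tilde D\setminus\overline{Q_1}.
\]
This is a backward parabolic equation with smooth coefficients, so $\phi$ is smooth there.

We now use the unique continuation theorem for second-order parabolic equations with smooth coefficients \cite{Miz,SS}. It states that a solution which vanishes near a point also vanishes near every point that can be joined to it, within the domain, by a path on which $t$ is constant. By Step 2, $\phi$ vanishes on $\operatorname{supp}f$. Hence $\int W^{0,f}d\nu=\langle\phi,f\rangle=0$.
\end{proof}

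\section{Proof of the main results}\label{sec:proof}

We write $U^g$ for the potential with datum $g$. Let $z_0$ be a point of $k$-dimensional radial focusing for the datum $g_0$, with profile $u_*$. For small $\rho,\delta>0$, let $\cN(g_0,z_0;\rho,\delta)$ be the set of pairs $(g,z)$ such that $g\in\cG$,
\[
\|g-g_0\|_\infty+|z-z_0|\le\delta,\qquad\text{and}\qquad U^g_{z,s}\text{ is $\eps(u_*)$-close to $u_*$ for all }s\in(0,\rho].
\]
We denote by $y(z)\in\R^{d-k}$ the $y$-component of $z$ in the coordinates adapted to $u_*$.

\begin{proposition}\label{prop:local}
For every sufficiently small $\rho$ there are $\delta,C>0$ and a subspace $F\subset\mathcal H$ with $\dim F=\dim E_1$, such that the following holds. If $(g,z)$ and $(\tilde g,\tilde z)$ belong to $\cN(g_0,z_0;\rho,\delta)$ and $\tilde g-g\in F$, then
\begin{equation}\label{eq:Lip}
\|\tilde g-g\|_\infty\le C\,|y(\tilde z)-y(z)| .
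\end{equation}
\end{proposition}

\begin{proof}
Put $\eta=c_0/4$ and $V=U^{g_0}_{z_0,\rho}$. Fix a basis $(Z_i)$ of $E_1$. We define a linear map $\Lambda:E\to C(\overline{Q_1})$ by
\[
\Lambda(u_*^m)=\partial_tV,\qquad\Lambda(\partial_lU_*)=\partial_lV\quad(l\le k),\qquad\Lambda(Z_i)=(W^{H_i,0})_{z_0,\rho},
\]
where the $H_i$ are given by Proposition \ref{prop:runge}. Recall that $V\to U_*$ in $C^1_{\rm loc}$ as $\rho\to0$. So, for every small $\rho$, we can arrange that
\begin{equation}\label{eq:Lambda}
\sup_{Q_1}|\Lambda Z-Z|\le\eta\|Z\|\qquad\text{for all }Z\in E.
\end{equation}
In particular $\Lambda$ is injective, so the $H_i$ are linearly independent. Let $F$ be the span of the functions $\partial_tH_i$.

Suppose that no $\delta$ and $C$ work. Then there are pairs $(g_j,z_j)$ and $(\tilde g_j,\tilde z_j)$ in $\cN(g_0,z_0;\rho,1/j)$ with
\[
\tilde g_j-g_j\in F,\qquad\|\tilde g_j-g_j\|_\infty>j\,|y(\tilde z_j)-y(z_j)| .
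\]
Let $c_j=\|\tilde g_j-g_j\|_\infty+|\tilde z_j-z_j|$. Along a subsequence, $(\tilde g_j-g_j)/c_j\to h\in F$ and $(\tilde z_j-z_j)/c_j\to(p,\tau)\in\R^d\times\R$. Here $(h,p,\tau)\ne0$, and the $y$-component of $p$ is zero.

Put $H=\int_0^th\,ds$. By Lemma \ref{lem:derivative} and the $C^1_{\rm loc}$ convergence of the potentials,
\[
\frac{U^{\tilde g_j}_{\tilde z_j,\rho}-U^{g_j}_{z_j,\rho}}{c_j}\ \longrightarrow\ (W^{H,0})_{z_0,\rho}+\rho^{-1}p\cdot\nabla V+\rho^{-1/\alpha}\tau\,\partial_tV
\]
uniformly on $Q_1$. The limit equals $\Lambda Z$ for some $Z\in E\setminus\{0\}$.

Proposition \ref{prop:cone} applies to each of these differences. Combined with \eqref{eq:Lambda}, it gives
\[
\inf_{W\in\cX_-}\ \sup_{Q_{1/2}}|Z-W|\le\eta\|Z\|+\eta(1+\eta)\|Z\|<c_0\|Z\| .
\]
This contradicts \eqref{eq:transverse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho$, $\delta$ and $F$ be as in Proposition \ref{prop:local}, and let $\cZ\subset\cG$ be the projection of $\cN(g_0,z_0;\rho,\delta)$. The conditions defining $\cN$ pass to the limit under convergence of $(g,z)$, and $z$ ranges in a compact set. So $\cZ$ is closed.

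For each $g\in\cZ$ choose $z(g)$ with $(g,z(g))\in\cN$. By \eqref{eq:Lip}, on each slice of $\cZ$ parallel to $F$ the datum $g$ is a Lipschitz function of $y(z(g))\in\R^{d-k}$. By \eqref{eq:dim}, $\cZ$ has codimension at least $(k-1)(k+2)/2$.

It remains to show that countably many such sets suffice. Let $\mathcal S$ be the set of triples $(g,z,u_*)$ such that $z$ is a point of radial focusing for $g$ with $k$-profile $u_*$. Define the distance between two triples as
\[
\|g-\tilde g\|_\infty+|z-\tilde z|+\sup_{Q_2}\big(|u_*-\tilde u_*|+|U_*-\tilde U_*|+|\sigma-\tilde\sigma|\big).
\]
This makes $\mathcal S$ a separable metric space.

To each triple we assign two positive integers. First choose $i$ with $2/i\le\eps(u_*)$. Then choose $j$ so large that Proposition \ref{prop:local} applies with $\rho=2^{-j}$, and that $U^g_{z,s}$ is $(1/i)$-close to $u_*$ for all $s\le2^{-j}$. Let $\mathcal S_{ij}$ be the set of triples which receive the pair $(i,j)$.

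Fix $(g_0,z_0,u_*)\in\mathcal S_{ij}$, with its constant $\delta$. Let $(g,z,\tilde u_*)\in\mathcal S_{ij}$ be at distance less than $\min\{\delta,1/i\}$ from it. Then $U^g_{z,s}$ is $(2/i)$-close to $u_*$ for all $s\le2^{-j}$, so $(g,z)\in\cN(g_0,z_0;2^{-j},\delta)$. By Lindel\"of's theorem, countably many of these neighbourhoods cover $\mathcal S_{ij}$. Taking the union over $i$ and $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Intersect each set given by Theorem \ref{thm:main}, for $2\le k\le d$, with the open set of positive functions in $C^\infty(\partial\Omega\times[0,T])$. The result is relatively closed, and meets every translate of the corresponding space $F$ in a Lebesgue null set. It is therefore nowhere dense and shy. A countable union of such sets is meagre, and is shy by \cite{HSY}.
\end{proof}

\appendix

\section{The elliptical mode}\label{app:ODE}

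\begin{proof}[Proof of Proposition \ref{prop:mode}]
By \eqref{eq:Gamma}, the equation $L_*\partial_iU_*=0$ reads
\begin{equation}\label{eq:ODE1}
-\alpha b\,\Gamma+\alpha\xi\Gamma'=A\Big(\Gamma''+\frac{k+1}{\xi}\Gamma'\Big)\qquad\text{on }(\xi_0,\infty).
\end{equation}
Likewise, $P(x')(-t)^{\alpha(b-\kappa)}G(\xi)$ is annihilated by $L_*$ if
\begin{equation}\label{eq:ODE2}
-\alpha(b-\kappa)G+\alpha\xi G'=A\Big(G''+\frac{k+3}{\xi}G'\Big).
\end{equation}
Put $q=\xi\Gamma'/\Gamma=\Phi/\Gamma-k$. Since $\Phi$ is increasing, $\Gamma<\Phi/k$, and so $q>0$. By \eqref{eq:ODE1}, the substitution $G=\Gamma h$ turns \eqref{eq:ODE2} into
\begin{equation}\label{eq:h}
h''+Bh'-V_\kappa h=0,\qquad B=\frac{2q+k+3}{\xi}-\frac{\alpha\xi}{A},\qquad V_\kappa=\frac{\alpha\kappa}{A}-\frac{2q}{\xi^2}.
\end{equation}
Let $\omega>0$ solve $\omega'=B\omega$. Then \eqref{eq:h} becomes $(\omega h')'=\omega V_\kappa h$.

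\smallskip\noindent\emph{Behaviour at the endpoints.}
Let $s=\xi-\xi_0\downarrow0$. From \eqref{eq:AG} we get
\[
q\sim\frac{m\,\xi_0}{(m-1)s},\qquad B\sim\frac{2m-1}{(m-1)s},\qquad V_\kappa=O(1/s).
\]
Thus $\omega\to0$ and $\omega|V_\kappa|\le C\omega'$ near $\xi_0$, uniformly for $\kappa\in[0,b]$. It follows that the Volterra equation
\[
h(\xi)=1+\int_{\xi_0}^\xi\frac1{\omega(\zeta)}\int_{\xi_0}^\zeta\omega V_\kappa h\ d\zeta'\,d\zeta
\]
has a unique continuous solution $h_\kappa$. This solution satisfies \eqref{eq:h}, is Lipschitz near $\xi_0$, and depends continuously on $\kappa$.

As $\xi\to\infty$, we have $q\to b$ and $1/A\sim c'\xi^{1/\alpha-2}$ with $c'>0$. Hence $B\sim-\alpha\xi/A$ and $\omega\to0$. For $\kappa>0$ we also have $V_\kappa\sim\alpha\kappa/A$.

\smallskip\noindent\emph{Choice of $\kappa$.}
Let $I$ be the set of $\kappa\in[0,b]$ for which $h_\kappa$ has a zero. Zeros are simple, so $I$ is relatively open.

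We have $0\in I$. Indeed $V_0<0$, so if $h_0$ stayed positive, then $\omega h_0'$ would be negative and decreasing. Since $\omega\to0$, this would force $h_0\to-\infty$.

We have $b\notin I$. For $\kappa=b$, equation \eqref{eq:ODE2} is a first-order linear equation for $G'$. So $G=\Gamma h_b$ is strictly monotone, and it vanishes at $\xi_0$.

Now let $\kappa=\sup I$. Then $\kappa\in(0,b]$ and $\kappa\notin I$, so $h=h_\kappa$ is positive.

\smallskip\noindent\emph{Decay of $h$.}
Choose $\xi_1$ such that $V_{\kappa'}>0$ on $[\xi_1,\infty)$ for all $\kappa'\ge\kappa/2$. Suppose that $h'(\xi_2)>0$ for some $\xi_2\ge\xi_1$. For $\kappa'$ near $\kappa$, we would then have $h_{\kappa'}>0$ on $[\xi_0,\xi_2]$ and $h_{\kappa'}'(\xi_2)>0$. By the equation, $h_{\kappa'}$ would keep increasing after $\xi_2$, and so $\kappa'\notin I$. This contradicts the definition of $\kappa$. Hence $h'\le0$ on $[\xi_1,\infty)$, and $h$ is bounded.

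Let $\mathcal M$ be the differential operator in \eqref{eq:h}. For each $e\in\R$,
\[
\mathcal M(\xi^{-e})=\xi^{-e}\Big(\frac{\alpha(e-\kappa)}{A}+O(\xi^{-2})\Big)\qquad(\xi\to\infty).
\]
Since $1/\alpha>1$, both $\mathcal M(\xi)$ and $\mathcal M(\xi^{-\kappa}-\xi^{-\kappa-1})$ are negative on some interval $[\xi_3,\infty)$ with $\xi_3>\max\{1,\xi_1\}$. On that interval $V_\kappa>0$, and the maximum principle gives
\[
h\le C(\xi^{-\kappa}-\xi^{-\kappa-1})+\delta\xi
\]
for every $\delta>0$, with $C$ independent of $\delta$. Therefore $h\le C\xi^{-\kappa}$.

Since $\Gamma\le C\xi^b$, we conclude that $|Z_P|\le C|x'|^{\theta-\kappa}$, where $\theta-\kappa\ge2$. This gives continuity on $\{x'=0\}$. Near a point with $t=0$ and $x'\neq0$, the function $Z_P$ is a bounded solution of a uniformly parabolic equation with smooth coefficients, so it extends smoothly to $t=0$. Finally, $Z_P$ is continuous across the interface because $\Gamma(\xi_0)=0$.
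\end{proof}

\section{A three-cylinder inequality}\label{app:three}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
For $W\in\cX$ we can write
\[
\mathsf S^NW=(\mathsf S|_{\cX_+})^{-N}\,\Pi\,\mathsf S^{2N}W+(\mathsf S|_{\cX_-})^N(W-\Pi W).
\]
Hence we can fix $N\ge1$ so large that
\begin{equation}\label{eq:three}
8\,\|\mathsf S^NW\|\le\|W\|+\|\mathsf S^{2N}W\|\qquad\text{for all }W\in\cX .
\end{equation}
Given $U$ and $\tilde U$, put
\[
n_i=2^{iN\lambda}\sup_{Q_{2^{-iN}}}|U-\tilde U|,\qquad i\ge0 .
\]

We claim that $4n_1\le n_0+n_2$ whenever $U$ and $\tilde U$ are $\eps$-close to $u_*$, provided $\eps$ is small. Otherwise there are pairs which are $\eps_j$-close, with $\eps_j\to0$, and satisfy $n_0+n_2<4n_1$. Divide their differences by $n_1$ and apply Lemma \ref{lem:compact}. The limit $W\in\cX$ has $\|\mathsf S^NW\|=1$ and $\|W\|+\|\mathsf S^{2N}W\|\le4$. This contradicts \eqref{eq:three}.

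Under the hypothesis of the proposition, the claim applies at every scale. So $4n_i\le n_{i-1}+n_{i+1}$ for all $i\ge1$, and in particular the sequence $(n_i)$ is convex. The hypothesis also gives $\sup_{Q_\rho}|U-\tilde U|\le2\eps\rho^\theta$. Since $\lambda<\theta$, it follows that $n_i\to0$. A convex sequence which tends to zero is non-increasing, so
\begin{equation}\label{eq:decay}
n_i\le n_0\qquad\text{for all }i .
\end{equation}

Now suppose that the proposition fails for some $\eta>0$. Take counterexamples $U_j,\tilde U_j$ with $\eps_j\to0$. They cannot coincide on $Q_1$, so we can put
\[
W_j=\frac{U_j-\tilde U_j}{\sup_{Q_1}|U_j-\tilde U_j|}.
\]
By Lemma \ref{lem:compact}, a subsequence converges uniformly on $Q_{1/2}$ to some $W\in\cX$. By \eqref{eq:decay}, $\|\mathsf S^{iN}W\|\le1$ for all $i$. This forces $\Pi W=0$, that is, $W\in\cX_-$. For large $j$ we have $\sup_{Q_{1/2}}|W_j-W|\le\eta$, which is a contradiction.
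\end{proof}

\begin{thebibliography}{99}

\bibitem{AA95} S. B. Angenent and D. G. Aronson, \emph{The focusing problem for the radially symmetric porous medium equation}, Comm. Partial Differential Equations \textbf{20} (1995), 1217--1240.

\bibitem{AA01} S. B. Angenent and D. G. Aronson, \emph{Non-axial self-similar hole filling for the porous medium equation}, J. Amer. Math. Soc. \textbf{14} (2001), 737--782.

\bibitem{AABL} S. B. Angenent, D. G. Aronson, S. I. Betel\'u and J. S. Lowengrub, \emph{Focusing of an elongated hole in porous medium flow}, Phys. D \textbf{151} (2001), 228--252.

\bibitem{Aro16} D. G. Aronson, \emph{The focusing problem for the porous medium equation: experiment, simulation and analysis}, Nonlinear Anal. \textbf{137} (2016), 135--147.

\bibitem{AG93} D. G. Aronson and J. Graveleau, \emph{A selfsimilar solution to the focusing problem for the porous medium equation}, European J. Appl. Math. \textbf{4} (1993), 65--81.

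\bibitem{BAA} S. I. Betel\'u, D. G. Aronson and S. B. Angenent, \emph{Renormalization study of two-dimensional convergent solutions of the porous medium equation}, Phys. D \textbf{138} (2000), 344--359.

\bibitem{CLW} A. Carlotto, Y. Li and Z. Wang, \emph{Non-persistence of strongly isolated singularities, and geometric applications}, arXiv preprint (2024).

\bibitem{DiB} E. DiBenedetto, \emph{Continuity of weak solutions to a general porous medium equation}, Indiana Univ. Math. J. \textbf{32} (1983), 83--118.

\bibitem{Diez} J. A. Diez, L. P. Thomas, S. Betel\'u, R. Gratton, B. Marino, J. Gratton, D. G. Aronson and S. B. Angenent, \emph{Noncircular converging flows in viscous gravity currents}, Phys. Rev. E \textbf{58} (1998), 6182--6187.

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

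\bibitem{Lax} P. D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. \textbf{9} (1956), 747--766.

\bibitem{LW} Y. Li and Z. Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, arXiv preprint (2022).

\bibitem{Miz} S. Mizohata, \emph{Unicit\'e du prolongement des solutions pour quelques op\'erateurs diff\'erentiels paraboliques}, Mem. Coll. Sci. Univ. Kyoto Ser. A \textbf{31} (1958), 219--239.

\bibitem{SS} J.-C. Saut and B. Scheurer, \emph{Unique continuation for some evolution equations}, J. Differential Equations \textbf{66} (1987), 118--139.

\bibitem{Sim} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{Vaz} J. L. V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford University Press, 2007.

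\bibitem{Whi} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991), 161--200.

\end{thebibliography}

\end{document}
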